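\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{mdframed}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Dt}{\Delta t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Convergence of the direct simulation Monte Carlo method to renormalised solutions of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
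\maketitle

\begin{abstract}
We study the direct simulation Monte Carlo (DSMC) method for the Boltzmann equation on the $d$-dimensional torus, with $N$ particles, cell size $h$ and time step $\Dt\ge0$. For all initial data of finite energy and entropy and on every time interval, we prove that subsequences of the empirical measures converge in law to DiPerna--Lions renormalised solutions whenever $h$, $\Dt$ and $(h+\Dt)/(Nh^d)$ tend to zero. The number of particles per cell may thus stay bounded or even tend to zero. For stochastic hard spheres that collide with probability $\varepsilon^\alpha$, this gives the Boltzmann--Grad limit for every $\alpha>0$, where $\alpha\ge d+1$ was needed before. The proof combines bounds in probability with stochastic compactness and assumes no regularity of the solution. An example shows that the condition on the parameters is optimal.
\end{abstract}

\section{Introduction}

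Rarefied gas flows are mostly computed with particles, since grids in phase space are expensive. The standard tool is Bird's DSMC method \cite{Bird}. It moves the particles freely over one time step and lets them collide at random inside small cells. In practice a cell holds a few dozen particles, however fine the mesh is. The law of large numbers in a single cell therefore cannot explain why the method works.

Our purpose is to prove convergence in this regime, for large data and large times. The problem is posed on $Z=\T^d\times\R^d$, where $\T^d=\R^d/\mathbb Z^d$ and $d\ge2$.
\begin{mdframed}
\noindent{\bf Boltzmann equation}
\begin{gather}
\partial_tf+v\cdot\nabla_xf=Q^+(f)-f\,\nu(f),\qquad f(0)=f_0,\label{B}\\
Q^+(f)=\iint B(v-v_*,\omega)f(v')f(v_*')\,d\omega\,dv_*,\qquad
\nu(f)=\iint B(v-v_*,\omega)f(v_*)\,d\omega\,dv_*,\nonumber\\
v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .\nonumber
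\end{gather}
\end{mdframed}
Here $d\omega$ is the uniform probability measure on $\Sp$. We put $\la v\ra=(1+|v|^2)^{1/2}$, $M(z)=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $H(g)=\int_Zg\log(g/M)$. The following data are fixed throughout, together with a time $T>0$.
\begin{mdframed}
\noindent collision kernel \dotfill $B(w,\omega)$, a continuous function of $|w|$ and $|w\cdot\omega|$, $0\le B\le C\la w\ra$;

\noindent initial datum \dotfill a probability density $f_0$ with $H_0:=H(f_0)<\infty$.
\end{mdframed}
Hard spheres correspond to $B=|w\cdot\omega|$. The condition on $f_0$ means that its energy and entropy are finite. For such data the available global solutions are those of DiPerna and Lions \cite{DL}.

\begin{Definition}\label{def}
A non-negative $f\in C([0,T];L^1(Z))$ is a \emph{renormalised solution} of \eqref{B} if
\begin{itemize}
\item its mass and momentum are constant, $\int|v|^2f(t)\le\int|v|^2f_0$ and $H(f(t))\le H_0$;
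\item for a.a.\ $(y,v)$, both $Q^+(f)$ and $f\nu(f)$ are integrable along $t\mapsto(t,y+tv,v)$, and
\[
f(t,y+tv,v)=f_0(y,v)+\int_0^t\big[Q^+(f)-f\nu(f)\big](r,y+rv,v)\,dr .
\]
\end{itemize}
\end{Definition}
This mild form implies the usual one. Indeed, $\nu(f)\in L^1_{loc}$, so the chain rule along characteristics gives $Q^+(f)/(1+f)\in L^1_{loc}$ and $(\partial_t+v\cdot\nabla_x)\log(1+f)=(Q^+(f)-f\nu(f))/(1+f)$ in distributions.

\subsection{The Monte Carlo method}

The particles $(x_i,v_i)$, $i=1,\dots,N$, are initially independent with law $f_0$. If $\Dt>0$, the positions are frozen between multiples of $\Dt$, and at these times $x_i$ is replaced by $x_i+\Dt\,v_i$. If $\Dt=0$, the particles move continuously. Each pair $\{i,j\}$ collides with parameter $\omega$ at the rate
\[
N^{-1}\,W_h(x_i,x_j,d\omega)\,B(v_i-v_j,\omega),
\]
and its velocities then change to $v_i',v_j'$. The non-negative measures $W_h$ are symmetric in the two positions and satisfy
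\begin{equation}\label{W}
\int_{\T^d}W_h(x,x_*,d\omega)\,dx_*=d\omega,\qquad W_h(x,x_*,\Sp)\le Ch^{-d}\,\one_{\{|x-x_*|\le Ch\}} .
\end{equation}
We have two examples in mind.
\begin{itemize}
\item \emph{DSMC}, in its version with exponential waiting times. The torus is divided into cubes of side $h$, and $W_h=h^{-d}d\omega$ if $x,x_*$ lie in the same cube, $W_h=0$ otherwise.
\item \emph{Stochastic hard spheres.} Here $\Dt=0$ and $W_h=h^{-d}V(|x-x_*|/h)\,\frac12(\delta_n+\delta_{-n})$, where $n$ is the direction of $x-x_*$ and $V$ is bounded, compactly supported and normalised.
\end{itemize}
The numerical solution is $f^N_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}$. The parameters $h\in(0,1]$ and $\Dt\in[0,1]$ depend on $N$. Except in Section~\ref{sec:opt}, we make the following assumption.
\begin{mdframed}
\noindent{\bf Assumption [Scaling]}
\begin{equation}\label{S}
h\to0,\qquad\Dt\to0,\qquad\varkappa:=\frac{h+\Dt}{Nh^d}\to0\qquad\mbox{as }N\to\infty .
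\end{equation}
\end{mdframed}
The number $\varkappa$ measures the chance that two particles collide once they have met.

\subsection{Bounds in terms of the data}

Let $\theta(t)=\Dt\lfloor t/\Dt\rfloor$, and $\theta(t)=t$ if $\Dt=0$. We describe a particle by its \emph{state} $z_i=(y_i,v_i)$, where $y_i=x_i-\theta(t)v_i$. The state changes only in collisions. For $z=(y,v)$ and $z_*=(y_*,v_*)$ put
\[
k_t(z,z_*,d\omega)=W_h(y+\theta(t)v,\,y_*+\theta(t)v_*,\,d\omega)\,B(v-v_*,\omega),\qquad a_t(z,z_*)=k_t(z,z_*,\Sp).
\]
Energy is conserved, so the jump process is well defined. Given the initial states, a history with collisions $(r_l,i_l,j_l,\omega_l)$ has the probability
\begin{equation}\label{hist}
\exp\Big(-\frac1N\sum_{i<j}\int a_r(z_i(r),z_j(r))\,dr\Big)\prod_l\frac1Nk_{r_l}\big(z_{i_l}(r_l-),z_{j_l}(r_l-),d\omega_l\big)\,dr_l .
\end{equation}
A collision is an involution that preserves the measure $k_t(z,z_*,d\omega)M(z)M(z_*)\,dz\,dz_*$. Hence $M^{\otimes n}$ is stationary for any number $n$ of particles. The time reversal on $[0,t]$ of the stationary process is the process of the same form with $\theta(r)$ replaced by $\theta(t-r)$. Relative entropy does not increase under a Markov evolution, so
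\begin{equation}\label{ent}
H\big(\mbox{law of }(z_i(t))_{i\le N}\,\big|\,M^{\otimes N}\big)\le NH_0\qquad\mbox{for all }t.
\end{equation}

From now on $C$ depends only on the data and on the test function in use. We need two estimates of the kernel:
\begin{equation}\label{K}
\int a_t(z,z_*)\la v\ra M(z)\,dz\le C\la v_*\ra,\qquad
\iint\Big(\int_0^Ta_t\,dt\Big)^2M(z)M(z_*)\,dz\,dz_*\le CN\varkappa .
\end{equation}
The first one follows from \eqref{W}. For the second one let $w=v-v_*$. The segment $\{y-y_*+\theta w:0\le\theta\le T\}$ passes within $Ch$ of at most $C\la w\ra$ lattice points. Each passage occupies a set of times $t$ of length at most $Ch/|w|+\Dt$. Thus $\int_0^Ta_t\,dt\le C\la w\ra^2h^{-d}(h/|w|+\Dt)$. Moreover $\int\!\int_0^Ta_t\,dt\,dy\le C\la w\ra$, and $1/|w|$ is locally integrable. This proves \eqref{K}.

\medskip
The entropy bound \eqref{ent} does not control the number of collisions, which is quadratic in the local density. This is the main obstacle to a convergence proof. Wagner \cite{Wag} proved that DSMC converges to a discretised equation as $N\to\infty$ with $h$ and $\Dt$ fixed. Nanbu's scheme was treated by Babovsky and Illner \cite{BI}, and rates for homogeneous models were obtained by Borghi and Pareschi \cite{BP}. M\'el\'eard \cite{Mel} let the interaction range shrink slowly, for small data. The formal joint limit is discussed in \cite{BPS}.

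The closest earlier result is due to Rezakhanlou \cite{Rez}. In his stochastic hard sphere model, particles within distance $\varepsilon$ collide with probability of order $\varepsilon^\alpha$, and $N\varepsilon^{d+\alpha-1}$ tends to a positive constant. He derived the Boltzmann equation for large data under the condition $\alpha\ge d+1$. In our notation $h=\varepsilon$ and $\varkappa\approx h^\alpha$, so he needs at least of order $h^{-d}$ particles in each interaction ball. Assumption \eqref{S} covers every $\alpha>0$, including the value $\alpha=1$ of a fixed number of particles per cell. The endpoint $\alpha=0$ is the scaling of deterministic hard spheres. There Lanford's theorem \cite{Lan} was extended to long times by Deng, Hani and Ma \cite{DHM}, provided the Boltzmann equation has a solution with a Gaussian upper bound. See \cite{DJW,OAI} for short-range potentials. No such bound is assumed here.

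Our use of bounds in probability and stochastic compactness has a precedent in the work of Luk\'a\v cov\'a-Medvi\v dov\'a, She and Yuan \cite{LSY} on the Monte Carlo method for the Navier--Stokes--Fourier system. They replace unavailable uniform estimates by \emph{bounds in probability}, pass to the limit by the Skorokhod theorem, and identify the limit by weak-strong uniqueness. In their setting the bounds in probability are a hypothesis. For DSMC we can prove them. In particular, the collision frequency accumulated along a typical free path is bounded in probability, although we have no control of its expectation.

We use several classical ideas. Exponential estimates at equilibrium are transferred to the actual process as in \cite{GPV,KOV}. The chain rule for entropy is used in the spirit of \cite{Csi}, and velocity averaging goes back to \cite{GLPS}. The limit is enclosed between a sub- and a supersolution as in \cite{DL}. The new ingredients are Proposition~\ref{P:rare}, which discards exceptional collisions in both directions of time, and Proposition~\ref{P:chaos}, which gives molecular chaos without any law of large numbers in a cell.

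Section~\ref{sec:stat} contains the bounds in probability. In Section~\ref{sec:chaos} we compute the limit of the collision flux. The main result, Theorem~\ref{T:main}, is proved in Section~\ref{sec:conv}, and Section~\ref{sec:opt} shows that \eqref{S} is optimal. Concluding remarks are in Section~\ref{sec:concl}.

\section{Statistical analysis of the particle system}\label{sec:stat}

\subsection{Comparison with equilibrium}

Let $\PP$ be the law of the method. Let $\QQ$ be the law of the same dynamics, with the same factor $1/N$, started from a Poisson process of intensity $NM$. It is stationary. With $K=1+\int\la v\ra^2f_0$ we define the event
\[
\cK=\Big\{\sum\nolimits_i\la v_i\ra^2\le KN\Big\},
\]
which does not depend on time. All events in this section are invariant under relabelling of the particles.

\begin{Proposition}[Change of measure]\label{P:change}
If $\QQ(E_N\cap\cK)\le e^{-bN}$ with some $b>H_0$, then $\PP(E_N)\to0$.
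\end{Proposition}
\begin{proof}
A Poisson variable of mean $N$ equals $N$ with probability at least $1/(C\sqrt N)$. Hence $d\PP/d\QQ\le C\sqrt N\prod_i(f_0/M)(z_i(0))$. By the law of large numbers, with $\PP$-probability tending to one, $\cK$ holds and this density is at most $e^{N(H_0+b)/2}$.
\end{proof}

Fix $s\le r$ and let $\Xi$ be the history on $[s,r]$. A \emph{single} is a particle without collisions in $(s,r]$. A \emph{couple} consists of two particles whose only collision in $(s,r]$ is one collision with each other. Its time is denoted by $u_{ij}$. Removing a single or a couple from $\Xi$ leaves a history of the remaining particles.

\begin{Lemma}[Removal of particles]\label{L:remove}
For measurable $\Phi\ge0$, with the second sum taken over ordered couples,
\begin{align}
\E_\QQ\sum_{i\ \rm single}\Phi(z_i(r),\Xi\setminus i)&\le N\int\E_\QQ\Phi(z,\Xi)\,M(z)\,dz,\label{M1}\\
\E_\QQ\sum_{(i,j)}\Phi(u_{ij},z_i(r),z_j(r),\Xi\setminus\{i,j\})&\le N\int_s^r\!\!\iint\E_\QQ\Phi(u,z,z_*,\Xi)\,a_u(z,z_*)M(z)M(z_*)\,dz\,dz_*\,du .\label{M2}
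\end{align}
\end{Lemma}
\begin{proof}
The configuration at time $s$ is Poisson, so Lemma~\ref{A:mecke} expresses the sums by adding one or two independent particles at time $s$. Suppose that these do not collide with the others. By \eqref{hist}, the probability of the history is then the product of the probabilities for the two groups alone and of a factor at most $1$. This gives \eqref{M1}. For a couple we get the factor $N^2\cdot N^{-1}k_u\,du$. We pass from incoming to outgoing states by the invariance of $k_uMM$ and obtain \eqref{M2}.
\end{proof}

\subsection{Exceptional collisions}

Let $\cD$ be the set of dyadic multiples of $T$ in $[0,T]$. The letters $\tau,\tau'$ denote numbers of the form $T2^{-m}$, and $[r]_\tau$ is the largest multiple of $\tau$ smaller than $r$. A particle is \emph{free} on an interval if it does not collide there. A collision at time $r$ is called \emph{$\tau$-clean} if both particles are free on $([r]_\tau,r)$.

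\begin{mdframed}
\begin{Proposition}[\textbf{Bounds in probability}]\label{P:rare}
Let $\eta>0$ and $s,t\in\cD$. Each of the following statements holds with $\PP$-probability tending to one as $N\to\infty$.
\begin{enumerate}
\item[(a)] For $\tau\le\tau_0(\eta)$, at most $\eta N$ particles collide in a given interval of length $\tau$.
\item[(b)] For $\tau$ small enough, at most $\eta N$ particles have a first collision in $(s,T]$ that is not $\tau$-clean.
\item[(c)] For any $\tau$, and $\tau'$ small enough, at most $\eta N$ of the $\tau$-clean collisions are followed within time $\tau'$ by another collision of one of the two particles.
\item[(d)] For $\tau$ small enough, at most $\eta N$ particles have a last collision in $(0,t]$ that is not $\tau$-clean.
\end{enumerate}
The smallness conditions are deterministic and independent of $N$.
\end{Proposition}
\end{mdframed}

\begin{proof}
Since $\eta$ is arbitrary, fixed factors in front of $\eta N$ do not matter. Let $X_r$ count certain collisions in $(s,r]$, with intensity $\lambda_r$. In the cases below, $X_r$ does not exceed the number of particles. Put $\gamma=(H_0+2)/\eta$ and $\Psi_r=e^{\gamma X_r}\one_\cK$. Suppose that on the time interval in question
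\begin{equation}\label{crit}
\E_\QQ[\lambda_r\Psi_r]\le Nc(r)\,\E_\QQ\Psi_r,\qquad\int c(r)\,dr\le e^{-\gamma}.
\end{equation}
As $\frac{d}{dr}\E_\QQ\Psi_r=(e^\gamma-1)\E_\QQ[\lambda_r\Psi_r]$, we get $\E_\QQ\Psi_r\le e^N$. Thus $\QQ(\{X_r>\eta N\}\cap\cK)\le e^{-(H_0+1)N}$, and $\PP(X_r>\eta N)\to0$ by Proposition~\ref{P:change}.

We verify \eqref{crit} by Lemma~\ref{L:remove}. The point is that the particles removed at time $r$ have not contributed to $X_r$, while their removal can only increase $\one_\cK$.

(a) Let $s$ be the left end of the interval, and count the collisions that involve a single. At most $2X$ particles collide, and $\lambda_r\le\frac1N\sum_{i\ \rm single}\sum_{j\ne i}a_r(z_i,z_j)$. By \eqref{M1} and \eqref{K},
\[
\E_\QQ[\lambda_r\Psi_r]\le C\,\E_\QQ\Big[\Psi_r\sum\nolimits_j\la v_j\ra\Big]\le CKN\,\E_\QQ\Psi_r .
\]
So \eqref{crit} holds if $CK\tau\le e^{-\gamma}$.

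(b) Let $s$ be a multiple of $\tau$, and let $\mathcal N_r$ be the set of particles that have collided in $([r]_\tau,r)$. Count the collisions between a single and a member of $\mathcal N_r$, but only at times when $|\mathcal N_r|\le\eta'N$. Removing a single does not change $\mathcal N_r$. On $\cK$ we have $\sum_{j\in\mathcal N_r}\la v_j\ra\le\sqrt{K\eta'}\,N$ at these times. Hence \eqref{M1} gives $c(r)=C\sqrt{K\eta'}$, and \eqref{crit} holds on $[s,T]$ for small $\eta'$. If $\tau\le\tau_0(\eta')$, then by (a) the restriction on $|\mathcal N_r|$ is satisfied at all times, with probability tending to one. In that case $X_T$ counts all the first collisions that are not $\tau$-clean.

(c) Let $s$ be a multiple of $\tau$. Count the collisions at times $r$ that involve a member of a couple with $u_{ij}\ge r-\tau'$. Summing over such ordered couples, we have
\[
\lambda_r\le\frac1N\sum_{(i,j)}\Big(\sum_{l\ne i,j}a_r(z_i,z_l)+a_r(z_i,z_j)\Big).
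\]
We apply \eqref{M2}, and then the first estimate in \eqref{K} twice. This gives
\[
c(r)=CK\tau'+\frac1N\int_0^T\!\!\iint a_u(z,z_*)\,a_r(z,z_*)\,M(z)M(z_*)\,dz\,dz_*\,du .
\]
By the second estimate in \eqref{K}, $\int_s^Tc\le C(\tau'+\varkappa)$. So \eqref{crit} holds for small $\tau'$ and large $N$. Every $\tau$-clean collision in $(s,s+\tau]$ creates a couple, and one collision destroys at most two couples. We sum over the $T/\tau$ values of $s$, with $\eta\tau/T$ in place of $\eta$.

(d) The proofs of (a)--(c) use only \eqref{K}, the form of the dynamics under $\QQ$, and Proposition~\ref{P:change}. Therefore (a)--(c) also hold, with $\PP$-probability tending to one, for the history on $[0,t]$ read backwards. By the backward form of (b) there is $\tau_1$ such that, with at most $\eta N$ exceptions, the last collision of a particle is $\tau_1$-clean in the backward sense. By the backward form of (c) there is $\tau'$ such that at most $\eta N$ of these collisions are preceded within time $\tau'$ by a collision of one of the two particles. The remaining ones are $\tau$-clean for all $\tau\le\tau'$. Altogether at most $3\eta N$ particles are exceptional.
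\end{proof}

\section{Molecular chaos}\label{sec:chaos}

Fix a continuous, compactly supported function $\phi(r,x,v,v_*,\omega)\ge0$, and write $B\phi$ for its product with $B(v-v_*,\omega)$. Let $\zeta_\ell$, $\ell\to0$, be continuous mollifiers on $\T^d$. For an interval $I\subset[0,T]$ define
\begin{align*}
A^N_I(z,z_*)&=\int_I\!\int\phi(r,y+\theta(r)v,v,v_*,\omega)\,k_r(z,z_*,d\omega)\,dr,\\
A^\ell_I(z,z_*)&=\int_I\!\int(B\phi)(r,y+rv,v,v_*,\omega)\,\zeta_\ell(y-y_*+r(v-v_*))\,d\omega\,dr,\\
(\cA_Ig)(z)&=\int_I\!\iint(B\phi)(r,y+rv,v,v_*,\omega)\,g(y+r(v-v_*),v_*)\,dv_*\,d\omega\,dr .
\end{align*}
We identify kernels with integral operators. The kernel $A^\ell_I$ is continuous and compactly supported, and $A^\ell_Ig=\cA_I(\zeta_\ell*_yg)$. As $\cA_I$ is bounded on $L^1(Z)$, we have $A_I^\ell g\to\cA_Ig$ in $L^1$ for $g\in L^1$.

\subsection{Deterministic densities}

\begin{Lemma}[Velocity averaging]\label{L:avg}
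The numbers $\epsilon_{N,\ell}=\sup_{\|p\|_\infty\le1}\|(A^N_I-A^\ell_I)p\|_{L^1}$ satisfy
\[
\lim_{\ell\to0}\limsup_{N\to\infty}\epsilon_{N,\ell}=0 .
\]
\end{Lemma}
\begin{proof}
By weak$^*$ compactness it suffices to prove the following. If $N_n\to\infty$, $\ell_n\to0$ and $p_n\to p$ weakly$^*$ in $L^\infty$, then $A_I^{N_n}p_n$ and $\cA_I(\zeta_{\ell_n}*p_n)$ both tend to $\cA_Ip$ in $L^1$.

For a fixed velocity support, these operators map $L^\infty$ to $L^1$ with norm at most $C\|B\phi\|_\infty$. By uniform approximation and linearity we may replace $B\phi$ by $\psi_1(r,x,v,\omega)\psi_2(v_*)$ with $\psi_1\in C_c$ and $\psi_2\in C_c^\infty$. Then
\begin{gather*}
A_I^{N_n}p_n(y,v)=\int_I\Big[\iint\psi_1(r,x,v,\omega)\,\varrho_n(r,x_*)\,W_{h_n}(x,x_*,d\omega)\,dx_*\Big]_{x=y+\theta_n(r)v}dr,\\
\varrho_n(r,x)=\int p_n(x-\theta_n(r)v,v)\,\psi_2(v)\,dv .
\end{gather*}
We may restrict $p_n$ to the support of $\psi_2$, so that it is bounded in $L^2(Z)$. The Fourier coefficients in $x$ are
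\[
\hat\varrho_n(r,m)=\int\hat p_n(m,v)\,\psi_2(v)\,e^{-2\pi i\theta_n(r)m\cdot v}\,dv,\qquad m\in\mathbb Z^d .
\]
Let $\mathcal L:L^2(\R^d)\to L^2(I)$ map $\hat p_n(m,\cdot)$ to $\hat\varrho_n(\cdot,m)$. The kernel of $\mathcal L\mathcal L^*$ is bounded by $C(1+|m||\theta_n(r)-\theta_n(r')|)^{-2}$, and $|\theta_n(r)-\theta_n(r')|\ge|r-r'|-\Dt_n$. Schur's test gives $\|\mathcal L\|^2\le C(\Dt_n+1/|m|)$. So the modes $|m|>L$ contribute at most $C(\Dt_n+1/L)$ to $\|\varrho_n\|_{L^2}^2$. Each single mode converges pointwise in $r$ and boundedly. Hence $\varrho_n$ converges in $L^2(I\times\T^d)$ to $\varrho=\int p(x-rv,v)\psi_2(v)\,dv$.

By \eqref{W} and the symmetry of $W_h$, the first formula is continuous in $\varrho_n$ from $L^1$ to $L^1$, uniformly in $n$. If $\varrho_n$ is replaced by a fixed continuous function, the formula converges uniformly, again by \eqref{W}. This proves $A_I^{N_n}p_n\to\cA_Ip$. Since $\zeta_{\ell_n}*p_n\to p$ weakly$^*$, the same argument with $\theta(r)=r$ and $x_*=x$ applies to the second sequence.
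\end{proof}

\subsection{Random particles}

We now replace the density $p$ by a set of particles, which may be selected using the future of the process. The sum over the partners of a particle splits into two halves. Given either half, the particle still has a conditional law of bounded entropy.

\begin{mdframed}
\begin{Proposition}[\textbf{Molecular chaos}]\label{P:chaos}
Let $u\in[0,T]$ and $z_j=z_j(u)$. Let $\xi_j\in\{0,1\}$ be random variables such that $(z_j,\xi_j)_{j\le N}$ is exchangeable. Then
\[
\lim_{\ell\to0}\limsup_{N\to\infty}\E\Big[1\wedge\Big|\frac1N\sum_{j\ne1}\xi_j\,(A^N_I-A^\ell_I)(z_1,z_j)\Big|\Big]=0 .
\]
\end{Proposition}
\end{mdframed}

\begin{proof}
Put $U=A_I^N-A_I^\ell$. This kernel is supported in a fixed bounded set of velocities. By \eqref{W} and \eqref{K},
\begin{equation}\label{U}
\sup_{z_*}\int|U(z,z_*)|\,dz\le C,\qquad\frac1N\iint U^2\,dz\,dz_*\le C\varkappa+\frac{C_\ell}N .
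\end{equation}
We split the $N-1$ terms into two groups of size at most $N/2$. By exchangeability it suffices to estimate $\E[1\wedge|S(z_{m+1})|]$, where $m\le N/2$ and
\[
S(z)=\frac1N\sum_{j\le m}\xi_jU(z,z_j).
\]
Let $\mathfrak m$ be the product of $M\,dz$ and the uniform law on $\{0,1\}$. By \eqref{ent}, the law of $(z_j,\xi_j)_{j\le N}$ has entropy at most $N(H_0+\log2)$ relative to $\mathfrak m^{\otimes N}$. Let $p_j$ be the conditional density of $(z_j,\xi_j)$ with respect to $\mathfrak m$, given the variables with smaller indices. Lemma~\ref{A:chain} yields
\begin{equation}\label{tail}
\PP\big(p_j(z_j,\xi_j)>L\big)\le C/\log L\qquad\mbox{for }j\le m+1,\ L>1 .
\end{equation}

Write $S=S_1+S_2+S_3$. The part $S_1$ collects the terms with $p_j(z_j,\xi_j)>L$. By \eqref{U} and \eqref{tail}, $\E\|S_1\|_{L^1}\le C/\log L$. The part $S_2$ is the sum of the conditional expectations of the remaining terms:
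\[
S_2(z)=\frac1{2N}\sum_{j\le m}\int U(z,z_*)\,p_j(z_*,1)\,\one_{\{p_j(z_*,1)\le L\}}M(z_*)\,dz_* .
\]
Thus $\|S_2\|_{L^1}\le L\epsilon_{N,\ell}$. Finally, $S_3(z)$ is a sum of martingale differences, so $\E\|S_3\|_{L^2}^2\le LN^{-1}\iint U^2\to0$. Letting $N\to\infty$, $\ell\to0$ and $L\to\infty$ in this order, we obtain from Lemma~\ref{L:avg} that $\lim_\ell\limsup_N\E\|S\|_{L^1}=0$.

The function $S$ depends only on the first $m$ variables. By \eqref{tail} with $j=m+1$,
\[
\E\big[1\wedge|S(z_{m+1})|\big]\le C/\log L+L\,\E\|S\|_{L^1}\qquad\mbox{for every }L>1 .
\]
This proves the claim.
\end{proof}

\subsection{Stochastic compactness and the collision flux}\label{sec:comp}

\begin{enumerate}
\item For $s\le t$ we introduce the measures
\[
\mu^N_{s,t}=\frac1N\sum_i\one_{\{i\ {\rm free\ on}\ (s,t]\}}\,\delta_{z_i(t)},\qquad\mu^N_t=\mu^N_{t,t}.
\]
Their energy is at most that of $\mu^N_0$. So the countable family $(\mu^N_{s,t})_{s,t\in\cD}$ is tight for the weak topology.

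\item By Lemma~\ref{A:sko}, any subsequence has a further subsequence along which the particle systems can be realised on one probability space, with
\[
\mu^N_{s,t}\to G_{s,t}\quad\mbox{weakly, for all }s\le t\mbox{ in }\cD,\quad\mbox{a.s.}
\]
We put $F_t=G_{t,t}$. Then $F_0=f_0$ and $G_{s,t}\le F_u$ for $s\le u\le t$. The measure $G_{s,t}$ increases with $s$ and decreases with $t$. Each $F_t$ has the mass and momentum of $f_0$ and at most its energy.

\item For $g\in C_c(Z)$ we have $\E_\QQ\exp(N\la\mu_t^N,g\ra)=\exp(N\int(e^g-1)M)$. Chebyshev's inequality and Proposition~\ref{P:change} give $\la F_t,g\ra-\int(e^g-1)M\le H_0$ a.s. Taking the supremum over a countable dense set of $g$, we see that $F_t$ is a density with $H(F_t)\le H_0$. Hence all the $G_{s,t}$ are densities.

\item By Proposition~\ref{P:rare}(a), $\int G_{t,t'}\ge1-\eta$ a.s.\ if $t'-t\le\tau_0(\eta)$. For such $t\le t'$ we get $\|F_t-F_{t'}\|_{L^1}\le2\eta$ and $\|G_{s,t}-G_{s,t'}\|_{L^1}\le\eta$. So $F_t$, and $G_{s,t}$ with $s\in\cD$, extend to $L^1$-continuous functions of the real variable $t$. The properties above persist, and
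\begin{equation}\label{mono}
G_{[r]_\tau,r}\nearrow F_r\qquad\mbox{as }\tau\searrow0,\quad r\in(0,T].
\end{equation}
\end{enumerate}

Let $s\le u<T$ belong to $\cD$. Consider the ordered pairs $(i,j)$ that collide at a time $r\in(u,T]$, with $i$ free on $(s,r)$ and $j$ free on $(u,r)$. Let $J^N_{s,u}$ be the sum of $\frac1N\delta_{(r,x_i,v_i,v_j,\omega)}$ over these collisions, with incoming velocities. A particle occurs at most once in each of the two roles. Thus $J^N_{s,u}$ has mass at most $1$, and its second velocity moments are bounded in probability.

\begin{mdframed}
\begin{Proposition}[\textbf{Collision flux}]\label{P:flux}
The measure $J_{s,u}$ with the density
\[
\one_{\{r>u\}}\,B(v-v_*,\omega)\,G_{s,r}(x-rv,v)\,G_{u,r}(x-rv_*,v_*)
\]
has mass at most $1$. For bounded continuous $\phi$ and any interval $I$, we have $\int\one_I(r)\phi\,dJ^N_{s,u}\to\int\one_I(r)\phi\,dJ_{s,u}$ in probability.
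\end{Proposition}
\end{mdframed}

\begin{proof}
The measures $J^N_{s,u}$ are tight and the limit is absolutely continuous. It is therefore enough to treat $I=[0,T]$ and compactly supported $\phi\ge0$.

\emph{Step 1: the compensator.} Write $z_i=z_i(u)$. The compensator of $\la J^N_{s,u},\phi\ra$ is $\frac1N\sum_i\mathcal C_i$, where
\[
\mathcal C_i=\frac1N\sum_{j\ne i}\int_u^T\one_{\{i\ {\rm free\ on}\ (s,r),\ j\ {\rm free\ on}\ (u,r)\}}\int\phi(r,y_i+\theta(r)v_i,v_i,v_j,\omega)\,k_r(z_i,z_j,d\omega)\,dr .
\]
There are at most $N$ jumps, each of size at most $C/N$. Hence
\begin{equation}\label{mart}
\E\Big|\la J^N_{s,u},\phi\ra-\frac1N\sum_i\mathcal C_i\Big|^2\le\frac CN,\qquad\E\,\mathcal C_i^2\le C .
\end{equation}
For the second bound, note that $\mathcal C_i\le\|\phi\|_\infty\Gamma_T$, where $\Gamma$ is the compensator of the first collision of $i$ after $u$. A process with at most one jump satisfies $\E[\Gamma_T-\Gamma_r\,|\,\mathcal F_r]\le1$. So $\E\Gamma_T^2=2\E\int(\Gamma_T-\Gamma_r)\,d\Gamma_r\le2$.

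\emph{Step 2: frozen sets of partners.} For $r\in\cD$, $r\ge u$, and an interval $I\subset(u,T]$ put
\[
R_i(I,r)=\frac1N\sum_{j\ne i}\one_{\{j\ {\rm free\ on}\ (u,r]\}}A^N_I(z_i,z_j),\qquad\hat R_i=R_i((u,T],u),\qquad\hat R=\cA_{(u,T]}F_u .
\]
We claim that for bounded Lipschitz $\Theta:\R^2\to\R$
\begin{equation}\label{lim}
\frac1N\sum_i\one_{\{i\ {\rm free\ on}\ (s,r]\}}\Theta\big(R_i(I,r),\hat R_i\big)\to\int G_{s,r}\,\Theta\big(\cA_IG_{u,r},\hat R\big)\,dz\quad\mbox{in probability}.
\end{equation}
By Proposition~\ref{P:chaos} we may replace $A^N$ by $A^\ell$, with an error that vanishes in the mean as $N\to\infty$ and then $\ell\to0$. For fixed $\ell$, the sum $R_i(I,r)$ becomes $(A^\ell_I\mu^N_{u,r})(z_i)+O(1/N)$. The functions $A^\ell_I\mu^N_{u,r}$ converge uniformly to $A^\ell_IG_{u,r}$, and $\mu^N_{s,r}\to G_{s,r}$ weakly. We conclude by letting $\ell\to0$, since $A^\ell_IG_{u,r}\to\cA_IG_{u,r}$ in $L^1$. The variable $\hat R_i$ is treated in the same way.

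Let $\chi_L(b)=\min\{1,(2-b/L)_+\}$. As $\hat R<\infty$ a.e., \eqref{lim} with $s=r=u$ shows that $\hat R_1$ is bounded in probability. By \eqref{mart} and the Cauchy--Schwarz inequality,
\begin{equation}\label{cut}
\lim_{L\to\infty}\limsup_{N\to\infty}\E\frac1N\sum_i\big(1-\chi_L(\hat R_i)\big)\mathcal C_i=0 .
\end{equation}

\emph{Step 3: passage to the limit.} Divide $(u,T]$ into intervals $I_m=(r_m,r_{m+1}]$ of length $\tau'$. Then
\[
\sum_m\one_{\{i\ {\rm free\ on}\ (s,r_{m+1}]\}}R_i(I_m,r_{m+1})\le\mathcal C_i\le\sum_m\one_{\{i\ {\rm free\ on}\ (s,r_m]\}}R_i(I_m,r_m).
\]
We multiply by $\chi_L(\hat R_i)$ and average over $i$. As $R_i(I,r)\le\hat R_i$, we can apply \eqref{lim} with $\Theta(a,b)=(a_+\wedge2L)\chi_L(b)$. The upper bound converges to
\[
\sum_m\int\chi_L(\hat R)\,G_{s,r_m}\,\cA_{I_m}G_{u,r_m}\,dz,
\]
and the lower bound converges to the same sum with $r_{m+1}$ in place of $r_m$.

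Now let $\tau'\to0$. The functions $G$ are $L^1$-continuous in time and bounded by $F_u$, and $\int\chi_L(\hat R)F_u\hat R\le2L$. By dominated convergence both sums tend to $\int\chi_L(\hat R(x-rv,v))\,\phi\,dJ_{s,u}$. So this integral is the limit in probability of $\frac1N\sum_i\chi_L(\hat R_i)\mathcal C_i$. By \eqref{mart} it is at most $\|\phi\|_\infty$. We let $L\to\infty$ and use monotone convergence, \eqref{cut} and \eqref{mart}.
\end{proof}

\section{Convergence of the Monte Carlo method}\label{sec:conv}

We denote by ${\rm d}_{BL}$ the bounded Lipschitz distance of measures on $Z$.

\begin{mdframed}
\begin{Theorem}[\textbf{Convergence}]\label{T:main}
Let $d\ge2$ and $T>0$, and let $f_0$ be a probability density with $H(f_0)<\infty$. Let $B$ and $W_h$ be as in Section~1, and assume \eqref{S}. Then every subsequence has a further subsequence along which the particle systems can be realised on one probability space so that
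\[
\sup_{t\in[0,T]}{\rm d}_{BL}\big(f^N_t,f(t)\big)\to0\qquad\mbox{in probability},
\]
where $f$ is almost surely a renormalised solution of \eqref{B}.
\end{Theorem}
\end{mdframed}

\begin{proof}
We use the limits of Section~\ref{sec:comp} and put $f(t,x,v)=F_t(x-tv,v)$. This function has the continuity and the bounds required in Definition~\ref{def}. With probability tending to one, Proposition~\ref{P:rare}(a) gives $\|\mu^N_t-\mu^N_{[t]_\tau}\|_{TV}\le2\eta$ for all $t\in(0,T]$. Together with the convergence at the times in $\cD$ and $|\theta(t)-t|\le\Dt$, this yields the uniform convergence of $f^N$.

It remains to derive the equation. For a density $g$ on $Z$, let $\nu_r(g)$ and $Q^+_r(g)$ be the values at $(y+rv,v)$ of $\nu$ and $Q^+$ applied to $(x,v)\mapsto g(x-rv,v)$. Put
\[
\Lambda_{s,t}=\int_s^t\nu_r(F_r)\,dr .
\]
By the energy bound, $\Lambda_{0,T}$ is locally integrable and hence finite a.e. Below, $s<t$ are multiples of $\tau$, and $t_k$ runs through the multiples of $\tau$ in $[s,t)$. We use countably many times, values of $\eta$ and test functions $\varphi\in C_c(Z)$, so all relations hold on one event of probability one.

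\begin{itemize}
\item \emph{Loss term.} The measure $\mu^N_s-\mu^N_{s,t}$ consists of the particles that collide in $(s,t]$. Those with a $\tau$-clean first collision contribute
\[
\sum_k\int\one_{(t_k,t_k+\tau]}(r)\,\varphi(x-\theta(r)v,v)\,dJ^N_{s,t_k}
\]
to the integral of $\varphi$. Replacing $\theta(r)$ by $r$ causes a uniformly small error. By Propositions~\ref{P:flux} and~\ref{P:rare}(b), for small $\tau$,
\[
\Big\|F_s-G_{s,t}-\int_s^tG_{s,r}\,\nu_r(G_{[r]_\tau,r})\,dr\Big\|_{L^1}\le\eta .
\]
From \eqref{mono} and monotone convergence we get $G_{s,t}=F_s-\int_s^tG_{s,r}\nu_r(F_r)\,dr$. By continuity this holds for all real $t\ge s$. For a.a.\ $z$ it is a linear ordinary differential equation, and therefore
\begin{equation}\label{loss}
G_{s,t}=F_s\,e^{-\Lambda_{s,t}} .
\end{equation}

\item \emph{Gain term, upper bound.} Let $\Pi^{N,\tau}$ be the sum of $\frac1N\delta_{z'}$ over both outgoing states $z'$ of all $\tau$-clean collisions in $(s,t]$. Then
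\[
\la\Pi^{N,\tau},\varphi\ra=\sum_k\int\one_{(t_k,t_k+\tau]}(r)\,\varphi(x-\theta(r)v',v')\,dJ^N_{t_k,t_k}.
\]
We apply Proposition~\ref{P:flux} and change variables from $(v,v_*)$ to $(v',v_*')$. It follows that $\la\Pi^{N,\tau},\varphi\ra\to\la\Pi^\tau,\varphi\ra$ in probability, where
\[
\Pi^\tau=\int_s^tQ^+_r(G_{[r]_\tau,r})\,dr\in L^1(Z),\qquad\Pi^\tau\nearrow\int_s^tQ_r^+(F_r)\,dr\quad\mbox{as }\tau\searrow0 .
\]
Each particle counted in $\mu^N_t-\mu^N_{s,t}$ is in the outgoing state of its last collision. By Proposition~\ref{P:rare}(d), $\int(F_t-G_{s,t}-\Pi^\tau)_+\le\eta$ for small $\tau$. Hence
\begin{equation}\label{up}
F_t-G_{s,t}\le\int_s^tQ^+_r(F_r)\,dr\qquad\mbox{a.e.}
\end{equation}

\item \emph{Gain term, lower bound.} Keep $\tau$ fixed and divide $(s,t]$ into intervals $(r_m,r_{m+1}]$ of length $\tau'$. Put $P_m=F_{r_{m+1}}-G_{r_m,r_{m+1}}\ge0$. By \eqref{loss} we have the telescoping sum
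\begin{equation}\label{tele}
F_t-G_{s,t}=\sum_mP_m\,e^{-\Lambda_{r_{m+1},t}}\ge e^{-\Lambda_{s,t}}\sum_mP_m .
\end{equation}
Consider an outgoing particle of a collision in $(r_m,r_{m+1}]$ that does not collide again before time $r_{m+1}$. Its outgoing state is counted in $\mu^N_{r_{m+1}}-\mu^N_{r_m,r_{m+1}}$, and a particle has only one such collision in each interval. By Proposition~\ref{P:rare}(c), $\int(\Pi^\tau-\sum_mP_m)_+\le2\eta$ for small $\tau'$. With \eqref{tele} and $\eta\to0$ this gives $\Pi^\tau\le e^{\Lambda_{s,t}}(F_t-G_{s,t})$. Letting $\tau\to0$, we obtain
\begin{equation}\label{low}
e^{-\Lambda_{s,t}}\int_s^tQ^+_r(F_r)\,dr\le F_t-G_{s,t}\qquad\mbox{a.e.}
\end{equation}
\end{itemize}

By \eqref{low}, $\int_0^TQ_r^+(F_r)\,dr<\infty$ a.e. We take $s=0$ in the identity in \eqref{tele}, bound each $P_m$ from both sides by \eqref{up} and \eqref{low}, and let $\tau'\to0$. For a.a.\ $z$ we have $\max_m\Lambda_{r_m,r_{m+1}}(z)\to0$, so both bounds have the same limit:
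\[
F_t=f_0\,e^{-\Lambda_{0,t}}+\int_0^tQ^+_r(F_r)\,e^{-\Lambda_{r,t}}\,dr,\qquad t\in\cD .
\]
The left-hand side is continuous in $t$ with values in $L^1$. The right-hand side is absolutely continuous in $t$ for a.a.\ $z$. So the identity holds for all $t$. Differentiating it gives $\partial_tF_t=Q^+_t(F_t)-F_t\nu_t(F_t)$, with both terms integrable in time for a.a.\ $z$. Thus $f$ is a renormalised solution.
\end{proof}

Whenever the limit is unique, the whole sequence converges in probability on the original space. A sufficient condition is the weak-strong uniqueness principle of Lions \cite{Lions}. We include a proof of the form needed in the next section.

\begin{Proposition}[Weak-strong uniqueness]\label{P:ws}
Let $g$ solve \eqref{B} along characteristics, with $0\le g\le Ae^{-\beta|v|^2}$ on $[0,T]$ for some $A,\beta>0$. Then every renormalised solution $f$ equals $g$.
\end{Proposition}
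\begin{proof}
Put $D=(g-f)_+$. Along a.a.\ characteristics its derivative is at most $Q^+(g)-Q^+(g\wedge f)+g\,\nu((f-g)_+)$. Hence $\int D(t)\le C\int_0^t\!\int\la v\ra|f-g|$. Since $g$ conserves mass and energy, we have $\int(f-g)_+=\int D$ and, for $L\ge1$,
\[
\int\la v\ra^2(f-g)_+\le\int\la v\ra^2D\le2L^2\int D+Ce^{-\beta L^2/2}.
\]
Using $\la v\ra\le L+\la v\ra^2/L$ and Gronwall's lemma, we get $\int D(t)\le Ce^{CL-\beta L^2/2}$. Letting $L\to\infty$ gives $D=0$, and so $f=g$.
\end{proof}

\section{Optimality of the scaling}\label{sec:opt}

If $\varkappa$ does not tend to zero, a particle accumulates a collision rate of order one during a single encounter. Too few particles then collide, as the following example with two beams shows.

\begin{mdframed}
\begin{Theorem}[\textbf{Failure of convergence}]\label{T:opt}
Consider DSMC with $d=3$ and $B=|w\cdot\omega|$. For every $c>0$ there are a bounded, compactly supported $f_0$ and a time $t>0$ with the following property. If $N\to\infty$, $h\to0$, $\Dt\to0$ and $\varkappa\ge c$, then no subsequence of $f^N_t$ converges in law to the value at time $t$ of a (possibly random) renormalised solution.
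\end{Theorem}
\end{mdframed}

\begin{proof}
Let $f_0$ be uniform on $\Sigma=\{(x,v):|v-e_1|\le\delta\mbox{ or }|v+e_1|\le\delta\}$, where $\delta\le1/4$. The constants $C$ below do not depend on $\delta$. We have $\int B\,d\omega=|w|/2$, and we put $\bar\nu=\int f_0\,\nu(f_0)$.

For a short time there is a solution $g$ with a Gaussian upper bound \cite{KS}. By Proposition~\ref{P:ws} it is the only renormalised solution. For two velocities in the same ball we have $B\le2\delta$. For opposite balls, $v'$ is uniformly distributed on the sphere with diameter $vv_*$, so it stays in $\Sigma$ with probability at most $C\delta^2$. Consequently $\int_\Sigma Q^+(f_0)\le C\delta$, and
\begin{equation}\label{ex1}
\int_\Sigma g(t)\le1-\bar\nu t+C\delta t+o(t)\qquad\mbox{as }t\to0 .
\end{equation}

Now consider the system of the particles $2,\dots,N$ alone, and put $\lambda_j(z)=\frac1N\int_0^ta_r(z,z_j(r))\,dr$. In the full system, by \eqref{hist}, particle $1$ is free on $(0,t]$ with probability $\int f_0\,\E e^{-\sum_j\lambda_j}\,dz$. Let $c'=c/18$ and $\gamma=1-(1-e^{-c'})/c'>0$. Then
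\[
1-e^{-\sum_j\lambda_j}\le\sum_j(1-e^{-\lambda_j})\le\sum_j\lambda_j-\gamma\sum_j\lambda_j\one_{\{\lambda_j\ge c'\}} .
\]
The same formula and the energy bound show that a given particle $j$ collides in $(0,t]$ with probability at most $Ct$. As $f_0$ does not depend on $x$, the Cauchy--Schwarz inequality gives $\int f_0\,\E\sum_j\lambda_j\le\bar\nu t+Ct^{3/2}$.

Call the concentric cube of side $h/2$ the core of a cell. Suppose that $j$ is free on $(0,t]$, that $v$ and $v_j$ lie in opposite balls, and that at some time $r\le t/2$ both positions lie in the core of one cell. The speeds are smaller than $2$, so both stay in that cell during the time interval $[\theta(r),\theta(r)+\max\{\Dt,h/8\})$. Its length is at least $(h+\Dt)/9$, and $a\ge h^{-3}/2$ on it. For large $N$ this gives $\lambda_j\ge\varkappa/18\ge c'$.

For a fixed $r$, particle $j$ is free on $(0,t]$ and lies in a core with probability at least $1/8-Ct\ge1/16$, if $t$ is small. An independent $z$ with law $f_0$ then lies in the same core and in the opposite ball with probability $h^3/16$. Integrating over $r\le t/2$, we get $\int f_0\,\E\sum_j\lambda_j\one_{\{\lambda_j\ge c'\}}\ge2^{-10}t\,(N-1)/N$. Free particles remain in $\Sigma$, and therefore
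\begin{equation}\label{ex2}
\liminf_{N\to\infty}\E f^N_t(\Sigma)\ge1-\bar\nu t+2^{-10}\gamma t-Ct^{3/2}.
\end{equation}
Choose first $\delta$ and then $t$ so small that \eqref{ex2} exceeds \eqref{ex1}. Since $\Sigma$ is closed, no subsequence of $f^N_t$ can converge in law to $g(t)$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Theorem~\ref{T:main} shows that the DSMC method converges to renormalised solutions of the Boltzmann equation for all data of finite energy and entropy and for all times. Besides $h,\Dt\to0$, the only requirement is that the number of particles per cell be large compared with $h+\Dt$. By Theorem~\ref{T:opt} this requirement is necessary. For stochastic hard spheres on the torus, the result covers the range $0<\alpha<d+1$ left open in \cite{Rez}. As in \cite{LSY}, bounds in probability take the place of uniform estimates. Here they follow from the reversibility of the equilibrium process and from the entropy of the data.

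Some questions remain. In general the convergence holds along subsequences and has no rate. We have not proved the entropy inequality with the dissipation term. Boundaries, kernels without angular cut-off and deterministic hard spheres are not covered.

\appendix
\section{Some basic probabilistic results}

\begin{Lemma}[Mecke formula, {\cite[Chapter 4]{LP}}]\label{A:mecke}
Let $\mathcal P$ be a Poisson process with a finite atomless intensity $\lambda$, and let $\Phi\ge0$ be measurable. Then, with the sum taken over $m$-tuples of distinct points of $\mathcal P$,
\[
\E\sum\Phi\big(z_1,\dots,z_m,\mathcal P\setminus\{z_1,\dots,z_m\}\big)=\int\E\,\Phi(z_1,\dots,z_m,\mathcal P)\,d\lambda^{\otimes m}.
\]
\end{Lemma}

\begin{Lemma}[Conditional entropies]\label{A:chain}
Let $Y_1,\dots,Y_N$ be exchangeable, with joint law of entropy at most $bN$ relative to $\mathfrak m^{\otimes N}$, where $\mathfrak m$ is a probability measure. Let $p_j$ be the conditional density of $Y_j$ given $Y_1,\dots,Y_{j-1}$. Then $\PP(p_j(Y_j)>L)\le(2b+1)/\log L$ for $j\le N/2+1$ and $L>1$.
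\end{Lemma}
\begin{proof}
The numbers $e_j=\E\int p_j\log p_j\,d\mathfrak m\ge0$ have sum at most $bN$, by the chain rule. They are non-decreasing in $j$, by exchangeability and convexity. So $e_j\le bN/(N-j+1)\le2b$. Since $p\log p\ge-1$, we obtain $\log L\cdot\E\int p_j\one_{\{p_j>L\}}\,d\mathfrak m\le e_j+1$.
\end{proof}

\begin{Lemma}[Skorokhod representation, {\cite[Theorems 4.30 and 6.10]{Kal}}]\label{A:sko}
Let $Y_N$ be random elements of Polish spaces, and let $\Phi_N$ be measurable maps into one Polish space. If the laws of $\Phi_N(Y_N)$ are tight, then along a subsequence there are copies $\tilde Y_N$ of $Y_N$ on one probability space such that $\Phi_N(\tilde Y_N)$ converges almost surely.
\end{Lemma}

\end{document}
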